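\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,a4wide}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\e}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cW}{\mathcal W}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\osc}{osc}

\title[Submodular random surfaces]
{Strict convexity of the surface tension of submodular random surfaces}
\author{Claude}
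\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the surface tension of a random height function on $\Z^d$ is
strictly convex for every coercive submodular potential of finite range. The
heights may be integer or real, and no Lipschitz constraint or upper growth
bound is imposed. This settles the strict convexity part of a conjecture of
Sheffield.

\medskip\noindent
Keywords: submodular potential, random surface, surface tension, four
functions theorem.

\smallskip\noindent
2020 Mathematics Subject Classification: 82B24, 82B20, 60K35.
\end{abstract}
\maketitle

\section{Introduction}

Random height functions on a lattice are the standard models for the surface
of a crystal. Their behavior on large scales is governed by a convex function
$\sigma$ of the slope, the \emph{surface tension}. A basic question is whether
$\sigma$ is strictly convex. A flat piece would allow the surface to split, at
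no cost, into regions with different slopes, and the macroscopic shape could
fail to be unique. Strict convexity was obtained by exact computation for
dimers \cite{CKP} and by analytic methods for uniformly convex potentials
\cite{DGI}; see \cite{AKM,Dario} for later results on real heights.

Sheffield \cite{S} proved it for convex nearest-neighbor pair potentials, with
integer or real heights, by the method of cluster swapping. He conjectured
that his results extend to \emph{submodular} potentials of finite range (see
the account in \cite[Section 1.2]{LT}). Cluster swapping, however, is tied to
pair interactions. Lammers and Tassy \cite{LT} found a different argument,
which applies to stochastically monotone models whose heights obey a Lipschitz
constraint. For integer heights it needs in addition a condition on $\sigma$
at the boundary of its domain. (See \cite{BO} for a recent application of
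their work.) The Lipschitz constraint is essential to their construction, and
the first of their open questions \cite[Section 1.4]{LT} is whether it can be
dropped. We show here that it can, for submodular potentials of finite range.

Let us describe the models. The heights take values in $E=\Z$ or $E=\R$, and
the energy of $u\colon\Z^d\to E$ is formally
\begin{equation}\label{energy}
\sum_{x\in\Z^d}F_x(u[x+\Sigma]).
\end{equation}
Here $\Sigma\subset\Z^d$ is finite, $u[x+\Sigma]=(u(x+y))_{y\in\Sigma}$, and
$F_x\colon E^\Sigma\to[0,+\infty]$ depends periodically on $x$. Each $F_x$ is
lower semicontinuous, is unchanged by the addition of a constant, grows at
least linearly with the gradient, and satisfies
\[
F_x(u\vee v)+F_x(u\wedge v)\le F_x(u)+F_x(v).
\]
The surface tension $\sigma(p)$ is the least free energy per site of an
invariant random surface with slope $p$.

Our main result (Theorem \ref{main}) is that $\sigma$ \emph{is strictly convex
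in the interior of the set where it is finite}. The potential may be finite
everywhere, may grow arbitrarily fast, and may impose one-sided or two-sided
constraints. In the Lipschitz case the theorem also removes the additional
condition of \cite{LT} for potentials of the form \eqref{energy}. As a
consequence, a minimizer of the free energy with an interior slope is never a
mixture of phases with different slopes (Corollary \ref{cor}). We do not treat
interactions of infinite range or monotone models which are not submodular,
both of which are allowed in \cite{LT}, nor the classification of Gibbs
measures.

The starting point is an idea of Chambolle, Giacomini and Lussardi
\cite[Proposition 3.4]{CGL}, related to the extension of Lov\'asz \cite{Lo}.
They deduce the convexity of a discrete total variation from its submodularity
by \emph{uncrossing}: two sets are replaced by their union and intersection,
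and this is repeated until the family is nested. We uncross the subgraph of
$u$ and the vertical translates of the subgraph of $v$, and arrive at the two
roundings of $(u+v)/2$. The energy does not increase in the process. It need
not decrease, and indeed the limit energies of \cite{CGL} are crystalline.

To obtain a gain we first integrate out the heights in a periodic array of
large boxes. The free energy of a box is again submodular in its boundary
values, and we show that for this new potential uncrossing is \emph{strictly}
favorable. A discrete Pr\'ekopa--Leindler inequality then adds up the gains of
all the boxes. Unlike the proofs in \cite{S,LT}, the argument makes no use of
the uniqueness of infinite clusters. Integrating out some variables to improve
convexity is a known device for real heights, see for instance \cite{CD}. The
log-concavity of increments and the truncation between two pyramids, which we
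also use, appear for pair potentials in \cite{S}.

Section \ref{prel} fixes the notation and states the inequalities which we
take from the literature. Section \ref{subm} deals with submodular potentials
in a finite box and contains the strict uncrossing inequality. The main result
is stated in Section \ref{tension} and proved in Subsections
\ref{torus}--\ref{strict}. Section \ref{examples} gives some examples.

\section{Notation and preliminaries}\label{prel}

Throughout, $d\ge1$, and $E$ is either $\Z$ with the counting measure or $\R$
with the Lebesgue measure. This measure and its products are denoted by
$\lambda$. We write $u\vee v$ and $u\wedge v$ for the pointwise maximum and
minimum, and we set
\[
u\sqcup v:=\Big\lceil\frac{u+v}2\Big\rceil,\quad
u\sqcap v:=\Big\lfloor\frac{u+v}2\Big\rfloor\quad\text{if }E=\Z,
\qquad
u\sqcup v=u\sqcap v:=\frac{u+v}2\quad\text{if }E=\R.
\]
We will often use that an inequality $w(y')-w(y)\le c$, with $c\in\Z$, passes
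from a real function $w$ to $\lfloor w\rfloor$ and $\lceil w\rceil$.
Expectations are denoted by $\av{\cdot}$, and the constant $C$ may change from
line to line.

\medskip\noindent
{\bf Two integral inequalities.} The following results are the main external
tools.

\begin{theorem}\label{ineq}
Let $V$ be a finite set and let $f_1,\dots,f_4\colon E^V\to[0,+\infty)$ be
Borel functions.
\begin{itemize}
\item[(i)] If $f_1(u)f_2(v)\le f_3(u\vee v)f_4(u\wedge v)$ for all $u,v$, then
$\int f_1\,d\lambda\int f_2\,d\lambda\le\int f_3\,d\lambda\int f_4\,d\lambda$.
\item[(ii)] If $f_1(u)f_2(v)\le f_3(u\sqcup v)f_3(u\sqcap v)$ for all $u,v$,
then $\int f_1\,d\lambda\int f_2\,d\lambda\le(\int f_3\,d\lambda)^2$.
\end{itemize}
\end{theorem}

Part (i) is the four functions theorem of Ahlswede and Daykin \cite{AD}; see
\cite{KR} for general product measures. It applies in particular to functions
of subsets of $V$. It also gives Holley's inequality: if two probability
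densities satisfy $f_1(u)f_2(v)\le f_1(u\vee v)f_2(u\wedge v)$, then every
coordinate is stochastically larger under $f_1$ than under $f_2$. Part (ii) is
the Pr\'ekopa--Leindler inequality \cite{Pr} when $E=\R$. For $E=\Z$ it is due
to Klartag and Lehec \cite{KL}; see also \cite{HKS}.

\medskip\noindent
{\bf Relative entropy.} For a probability measure $\mu$ and a finite measure
$\nu$ on $E^V$ let $\cH(\mu|\nu):=\int\log(d\mu/d\nu)\,d\mu$, with the value
$+\infty$ if there is no density. This is lower semicontinuous in $\mu$ for
the weak convergence. By Jensen's inequality, every partition into $k$ Borel
sets $\cA_j$ satisfies
\begin{equation}\label{partition}
\cH(\mu|\nu)\ge-\sum_j\mu(\cA_j)\log\nu(\cA_j)-\log k .
\end{equation}
Taking $k=2$, we see that a family of measures with $\cH(\mu|\nu)\le C$ is
uniformly absolutely continuous with respect to $\nu$.

\medskip\noindent
{\bf Gradient measures.} We fix a period $\ell\in\N=\{1,2,\dots\}$. Let $\cM$
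be the set of probability laws on functions $u\colon\Z^d\to E$, taken modulo
constants, which are invariant under the translations in $\ell\Z^d$ and have
integrable increments. We normalize $u(0)=0$. For $\mu\in\cM$ there is an
integrable random vector $\xi$, the \emph{asymptotic slope}, such that
\begin{equation}\label{ergodic}
\av{|u(x)-\xi\cdot x|}=o(|x|)\qquad\text{as }|x|\to\infty.
\end{equation}
Indeed $u(k\ell e_i)/(k\ell)$ has a limit $\xi_i$ in $L^1$ by the ergodic
theorem. This limit is invariant under all of $\ell\Z^d$, because the
increments along two parallel segments differ by a quantity bounded in $L^1$.
Joining $0$ to $x$ by $d$ segments gives \eqref{ergodic}. The \emph{slope} of
$\mu$ is $p:=\av{\xi}$, and $\av{u(x)}-p\cdot x$ is $\ell\Z^d$-periodic.

\section{Submodular potentials and uncrossing}\label{subm}

Let $\Sigma\subset\Z^d$ be a finite set containing $0,e_1,\dots,e_d$, and let
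$\rho$ be its diameter in the norm $|\cdot|_\infty$.

\begin{definition}\label{potential}
A \emph{submodular potential} is a family of proper lower semicontinuous
functions $F_x\colon E^\Sigma\to[0,+\infty]$, $\ell\Z^d$-periodic in
$x\in\Z^d$, such that for some $c_0>0$ and all $u,v\in E^\Sigma$, $a\in E$,
\begin{itemize}
\item[(S)] $F_x(u\vee v)+F_x(u\wedge v)\le F_x(u)+F_x(v)$;
\item[(G)] $F_x(u+a)=F_x(u)$;
\item[(A)] $F_x(u)\ge c_0\sum_{i=1}^d|u(e_i)-u(0)|$.
\end{itemize}
\end{definition}

Condition (A) is the coercivity assumption of \cite{CGL}. Adding a constant to
$F_x$ does not change the model, so it is enough to have (A) up to an additive
constant. For a function $u$ defined on a set containing $x+\Sigma$, we write
$F_x(u)$ in place of $F_x(u[x+\Sigma])$.

The next two statements are well known in discrete convex analysis \cite{Mu}.
We prove the first by the uncrossing argument of \cite{CGL}, with (G) in place
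of the coarea formula.

\begin{proposition}\label{midpoint}
For all $u,v\in E^\Sigma$,
\[
F_x(u\sqcup v)+F_x(u\sqcap v)\le F_x(u)+F_x(v).
\]
In particular $F_x$ is convex if $E=\R$.
\end{proposition}

\begin{proof}
Let $a$ be a point of $E$ nearest to $\frac12(\max(u-v)+\min(u-v))$. Replace
$(u,v)$ by
\[
\big(u\vee(v+a),\ (u\wedge(v+a))-a\big).
\]
The sum $u+v$ is preserved, and $F_x(u)+F_x(v)$ does not increase, by (S) and
(G). The new difference is $|u-v-a|+a$.

If $E=\Z$, the oscillation of the difference decreases as long as it is at
least $2$. After finitely many steps, and after exchanging $u$ and $v$ if
necessary, $u-v$ takes its values in $\{2j,2j+1\}$ for some $j$. Then
$u\sqcup v=u-j$ and $u\sqcap v=v+j$, and (G) gives the result.

If $E=\R$, each step divides the oscillation by at least $2$. Both functions
therefore converge modulo constants to $(u+v)/2$, and we conclude by lower
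semicontinuity.
\end{proof}

For distinct $y,y'\in\Sigma$ let
$c_x(y,y'):=\sup\{u(y')-u(y):F_x(u)<+\infty\}\in E\cup\{+\infty\}$.

\begin{lemma}\label{domain}
Suppose that $u\in E^\Sigma$ satisfies $u(y')-u(y)\le c_x(y,y')$ for all
$y\ne y'$, with strict inequalities if $E=\R$. Then $F_x(u)<+\infty$.
\end{lemma}

\begin{proof}
By (G) there are $v_{y,y'}$ with $F_x(v_{y,y'})<+\infty$, $v_{y,y'}(y)=u(y)$
and $v_{y,y'}(y')\ge u(y')$. Then
$u=\bigwedge_y\bigvee_{y'\ne y}v_{y,y'}$, and (S) applies.
\end{proof}

If $E=\R$, we redefine $F_x$ to be $+\infty$ outside the open polyhedron
described in the Lemma. This changes $F_x$ only on finitely many hyperplanes,
so it affects none of the measures below. It preserves (S), (G), (A) and
convexity, and lower semicontinuity will not be used again. Now
$\{F_x<+\infty\}$ is open, and $F_x$ is continuous there.

For distinct $y,y'\in\Z^d$ let $c(y,y')$ be the minimum of $c_x(y-x,y'-x)$
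over all $x$ with $y,y'\in x+\Sigma$, or $+\infty$ if there is no such $x$. We
call a real function $w$ \emph{admissible} if
\begin{equation}\label{constraints}
w(y')-w(y)\le c(y,y')\qquad\text{for all }y\ne y',
\end{equation}
with strict inequalities when $E=\R$. Thus $u\colon\Z^d\to E$ is admissible
exactly when all the $F_x(u)$ are finite.

We will need to know when equality holds in the four functions theorem. This
question has been studied in general (see \cite{AK}). The case which we use
has a short direct proof.

\begin{lemma}\label{cut}
Let $V$ be a finite set and $\partial\subset V$. Let
$G\colon2^V\to[0,+\infty]$ be submodular, with $G(S)=G(V\setminus S)$ for all
$S$. For $A\subset\partial$ set
\[
X_G(A):=\sum_{S\,:\,S\cap\partial=A}e^{-G(S)} .
\]
Then $X_G(A)\le X_G(\emptyset)$. If equality holds and $G(\emptyset)<+\infty$,
there is a set $S$ with $S\cap\partial=A$ and $G(S)=G(\emptyset)$.
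\end{lemma}

\begin{proof}
By symmetry and Theorem \ref{ineq}(i),
\[
X_G(A)^2=X_G(A)X_G(\partial\setminus A)\le X_G(\emptyset)X_G(\partial)
=X_G(\emptyset)^2 .
\]
Now group the pairs $(S,S')$ in the product $X_G(A)X_G(\partial\setminus A)$
according to $P=S\cap S'$ and $R=S\triangle S'\supset\partial$. For every
$A\subset\partial$ we get
\[
X_G(A)^2=\sum_{P,R}X_{G_{P,R}}(A),\qquad
G_{P,R}(D):=G(P\cup D)+G(P\cup(R\setminus D)),\quad D\subset R .
\]
Each $G_{P,R}$ is symmetric and submodular on $2^R$, so the first part applies
to every term. Hence equality for $G$ forces equality for every $G_{P,R}$, and
in particular for $G_{\emptyset,V}=2G$. By induction equality holds for
$2^kG$, and therefore
\[
2^{|V|}\exp\Big(-2^k\min_{S\cap\partial=A}G(S)\Big)\ge
\exp\big(-2^kG(\emptyset)\big)\qquad\text{for all }k .
\]
So the minimum is at most $G(\emptyset)$. On the other hand
$2G(S)=G(S)+G(V\setminus S)\ge2G(\emptyset)$ for every $S$.
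\end{proof}

We now introduce the free energy of a box. Fix a coordinate direction $i$ and
$K\in\ell\N$, and let
\[
z:=Ke_i,\qquad\Gamma:=\{0,e_i,2e_i,\dots,z\}.
\]
Let $B:=\{-L,\dots,L\}^d$, with $L$ so large that $\Gamma+\Sigma\subset B$.
Set $\bar B:=\{-L-\rho,\dots,L+\rho\}^d$ and $\partial:=\bar B\setminus B$.
For $u\in E^{\bar B}$ and $\eta\in E^\partial$ let
\[
H(u):=\sum_{x\,:\,(x+\Sigma)\cap B\ne\emptyset}F_x(u),\qquad
W(\eta):=-\log\int_{\{u=\eta\text{ on }\partial\}}e^{-H(u)}\,d\lambda ,
\]
where we integrate over the heights in $B$. The integral is finite by (A).

An \emph{extension} of $\eta$ is a function $u$ with $u=\eta$ on $\partial$
and $H(u)<+\infty$. There is one if and only if $W(\eta)<+\infty$. In that
case let $\av{\cdot}_\eta$ be the expectation for the density proportional to
$e^{-H}$ on the extensions, and set
\[
g(\eta):=\av{u(z)-u(0)}_\eta .
\]
Both $W$ and $g$ are unchanged by the addition of a constant. If $E=\R$, the
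set $\{W<+\infty\}$ is open, and $W$ and $g$ are continuous there. This
follows by dominated convergence, since $e^{-H}$ is continuous outside
finitely many hyperplanes.

When $W(\eta)$ and $W(\eta')$ are finite, Proposition \ref{midpoint} and
Theorem \ref{ineq}(ii) give
\begin{equation}\label{Delta}
\Delta(\eta,\eta'):=W(\eta)+W(\eta')-W(\eta\sqcup\eta')-W(\eta\sqcap\eta')\ge0 .
\end{equation}
This quantity does not change if a constant is added to either argument. (For
$E=\Z$, adding $1$ exchanges $\eta\sqcup\eta'$ and $\eta\sqcap\eta'$ modulo
constants.) Constraints can freeze the heights in $B$, and then there may be no
gain. The following notion excludes this.

\begin{definition}\label{flex}
A boundary condition $\eta$ is \emph{flexible} if there are $T\in\N$ and two
extensions $w\le w'$ of $\eta$ such that $w'=w+T$ on $\Gamma+\Sigma$ and
$F_x(w)<c_0T$ for all $x\in\Gamma$.
\end{definition}

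The flexible boundary conditions form an open set. The next result is the
strict uncrossing inequality.

\begin{proposition}\label{key}
If $\eta$ is flexible, $W(\eta')<+\infty$ and $g(\eta)-g(\eta')>1$, then
$\Delta(\eta,\eta')>0$.
\end{proposition}

\begin{proof}
Let $\phi(y):=\av{u(y)}_\eta-\av{u(y)}_{\eta'}$. Since $\phi(z)-\phi(0)>1$, we
can add an element of $E$ to $\eta'$ so that
\begin{equation}\label{signs}
\phi(0)<0<\phi(z).
\end{equation}
Set $\eta^+:=\eta\vee\eta'$, $\eta^-:=\eta\wedge\eta'$ and
$A:=\{y\in\partial:\eta(y)>\eta'(y)\}$. Suppose that $\Delta(\eta,\eta')=0$.
Since $\eta^++\eta^-=\eta+\eta'$, inequality \eqref{Delta} for the pair
$(\eta^+,\eta^-)$ gives
\begin{equation}\label{nogain}
W(\eta)+W(\eta')\le W(\eta^+)+W(\eta^-).
\end{equation}
We will show that the box then splits into two independent parts, one
containing $0$ and the other $z$, and that flexibility forbids this.

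\smallskip\noindent
\emph{Step 1: a cut with no cost.}
Consider pairs $u^-\le u^+$ in $E^{\bar B}$ with $u^\pm=\eta^\pm$ on
$\partial$. Let $\pi$ be the measure on these pairs which is the product, over
the sites of $B$, of $\lambda\otimes\lambda$ restricted to $\{s\le t\}$, with
weight $1/2$ on the diagonal. For $S\subset\bar B$ let $[v,v']_S$ be the
function equal to $v$ on $S$ and to $v'$ elsewhere. For each pair, the
function
\[
G(S):=H([u^+,u^-]_S)+H([u^-,u^+]_S)
\]
is symmetric and submodular. Sorting two configurations site by site, we find
\[
e^{-W(\eta)-W(\eta')}=\int X_G(A)\,d\pi,\qquad
e^{-W(\eta^+)-W(\eta^-)}=\int X_G(\emptyset)\,d\pi .
\]
By \eqref{nogain} and Lemma \ref{cut}, we have $X_G(A)=X_G(\emptyset)$ for
$\pi$-almost every pair. Hence for almost every pair with $H(u^\pm)<+\infty$
there is a set $S$ such that
\begin{equation}\label{freecut}
S\cap\partial=A,\qquad H([u^+,u^-]_S)+H([u^-,u^+]_S)=H(u^+)+H(u^-).
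\end{equation}

\smallskip\noindent
\emph{Step 2: choice of the pair.}
Let $w,w'$ be as in Definition \ref{flex}. Take a sequence which starts with
$w,w'$ and consists of a dense set of extensions of $\eta$ and a dense set of
extensions of $\eta'$. For large $k$, the supremum and the infimum of its
first $k$ terms are extensions of $\eta^+$ and $\eta^-$, by (S). Call them
$u_k^+$ and $u_k^-$. If $E=\R$, we raise $u^+_k$ and lower $u_k^-$ slightly on
$B$, so that they remain extensions and the pair avoids the null set of Step 1.

Every extension of $\eta$ or $\eta'$ lies between $u_k^-$ and $u_k^+$ for
large $k$. (For $E=\R$ we use here that the set of extensions is open.) By
dominated convergence, we can therefore fix a pair $u^\pm=u_k^\pm$ such that
\eqref{signs} still holds when both measures are conditioned on
\[
\cI:=\{v:u^-\le v\le u^+\}.
\]
We have $w,w'\in\cI$. Let $S$ satisfy \eqref{freecut} for this pair; from now
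on we omit the subscript $S$.

\smallskip\noindent
\emph{Step 3: splitting.} We claim that
\begin{equation}\label{split}
H(v)+H(u^-)=H([v,u^-])+H([u^-,v])\qquad\text{for all }v\in\cI .
\end{equation}
The inequality ``$\le$'' is submodularity. For the other one we may assume
$H(v)<+\infty$. By submodularity again,
\begin{align*}
H([u^+,u^-])+H(v)&\ge H([u^+,v])+H([v,u^-]),\\
H([u^+,v])+H([u^-,u^+])&\ge H(u^+)+H([u^-,v]).
\end{align*}
All these terms are finite. Adding the two lines and using \eqref{freecut}
proves the claim.

Thus both conditioned measures are products of a law on $B\cap S$ and a law on
$B\setminus S$. The first factor depends only on the boundary values in $A$,
where $\eta\ge\eta'$. The second depends only on those in
$\partial\setminus A$, where $\eta\le\eta'$. By Holley's inequality, the
difference of the conditioned means is nonnegative on $B\cap S$ and
nonpositive on $B\setminus S$. It follows from \eqref{signs} that $z\in S$ and
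$0\notin S$. Hence there is $x\in\Gamma$ such that exactly one of $x$ and
$x+e_i$ belongs to $S$.

By \eqref{split}, $H([w',w])+H([w,w'])=H(w)+H(w')<+\infty$. Each term of $H$
satisfies ``$\ge$'' in this relation, by (S), so each satisfies it with
equality. For the term $F_x$, since $w'=w+T$ on $x+\Sigma$, this reads
\[
F_x(w+T\chi_S)+F_x(w+T\chi_{\bar B\setminus S})=2F_x(w)<2c_0T .
\]
But if $t=w(x+e_i)-w(x)$, then by (A) the left-hand side is at least
$c_0(|t+T|+|t-T|)\ge2c_0T$. This is a contradiction.
\end{proof}

\section{Strict convexity of the surface tension}\label{tension}

For $n\in\ell\N$ let $Q_n:=\{0,\dots,n-1\}^d$. For $u\in E^{Q_n}$ and
$x\in Q_n$ let $F^n_x(u):=F_x(u)$ if $x+\Sigma\subset Q_n$. Otherwise let
$F_x^n(u):=c_0\sum_i|u(x+e_i)-u(x)|$, the sum being over those $i$ with
$x+e_i\in Q_n$. Set
\[
H_n:=\sum_{x\in Q_n}F^n_x,\qquad
\nu_n:=e^{-H_n}\lambda\quad\text{on }\{u\in E^{Q_n}:u(0)=0\}.
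\]
The function $H_n$ satisfies (S), (G) and the inequality of Proposition
\ref{midpoint}. Integration along a spanning forest shows that, for $c>0$ and
$D\subsetneq Q_n$,
\begin{equation}\label{forest}
\int_{E^D}\exp\Big(-c\sum|u(y)-u(y')|\Big)\,d\lambda\le C(c)^{|D|},
\end{equation}
where the sum is over the edges $yy'$ of $Q_n$ which meet $D$. In particular
$\nu_n$ has mass at most $e^{C_0n^d}$ for some constant $C_0$.

Following \cite{S,LT}, we define the \emph{specific free energy} of
$\mu\in\cM$ and the \emph{surface tension} by
\[
\cF(\mu):=\limsup_{n\to\infty}n^{-d}\,\cH(\mu_{Q_n}|\nu_n),\qquad
\sigma(p):=\inf\{\cF(\mu):\mu\in\cM\text{ has slope }p\},
\]
where $\mu_{Q_n}$ is the marginal on $Q_n$. The boundary terms which we have
put in $H_n$ serve to make $\nu_n$ finite. Their mean is $O(n^{d-1})$, so they
do not affect $\cF$.

Let $P$ be the set of $p\in\R^d$ for which there is an admissible real
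function $w$ such that $w(x)-p\cdot x$ is $\ell\Z^d$-periodic. This set is
convex, and we denote its interior by $U$. If the potential is finite
everywhere, then $U=\R^d$.

We will compute $\sigma$ on a torus. For $n\in\ell\N$ and $p\in U$ with
$np\in E^d$, let $\Omega_{n,p}$ be the set of $u\colon\Z^d\to E$ with $u(0)=0$
and $u(x+ne_i)=u(x)+np_i$ for all $x$ and $i$. We identify it with
$E^{Q_n\setminus\{0\}}$ and set
\[
J_n:=\sum_{x\in Q_n}F_x,\qquad
Z_{n,p}:=\int_{\Omega_{n,p}}e^{-J_n}\,d\lambda,\qquad
\sigma_n(p):=-n^{-d}\log Z_{n,p}.
\]

\begin{proposition}\label{periodic}
We have $\sigma=+\infty$ outside $P$. If $p\in U$ and $p_n\to p$ with
$np_n\in E^d$, then $\sigma(p)$ is finite, the infimum defining it is
attained, and
\[
\sigma(p)=\lim_{n\to\infty}\sigma_n(p_n).
\]
Moreover there is a convex function $s\colon\R^d\to[-C_0,+\infty]$, equal to
$\sigma$ on $U$, such that $\cF(\mu)\ge\av{s(\xi)}$ for every $\mu\in\cM$.
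\end{proposition}

In particular $U$ is the interior of $\{\sigma<+\infty\}$. We can now state
our main theorem.

\begin{theorem}\label{main}
Let $d\ge1$, let $E=\Z$ or $E=\R$, and let $(F_x)$ be a submodular potential
in the sense of Definition \ref{potential}. Then $\sigma$ is strictly convex
on the interior $U$ of $\{\sigma<+\infty\}$.
\end{theorem}

\begin{corollary}\label{cor}
Let $p\in U$, and let $\mu\in\cM$ have slope $p$ and satisfy
$\cF(\mu)=\sigma(p)$. Then the asymptotic slope $\xi$ equals $p$ almost
surely.
\end{corollary}

\begin{proof}
The function $s$ is convex on $\R^d$ and strictly convex near $p$. So an
affine function $a$ which supports $s$ at $p$ touches it only at $p$. Since
$\av{s(\xi)}\le\cF(\mu)=s(p)=\av{a(\xi)}$, we get $\xi=p$ almost surely.
\end{proof}

We establish some estimates on the torus in Subsection \ref{torus}. We then
prove Proposition \ref{periodic} in Subsection \ref{formula} and Theorem
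\ref{main} in Subsection \ref{strict}.

\subsection{Estimates on the torus}\label{torus}

In this subsection $p$ ranges over a fixed compact subset of $U$, on which the
constants may depend. We begin with some reference configurations.

\begin{lemma}\label{reference}
There is an interval $I=[0,\kappa]$, with $\kappa=0$ if $E=\Z$ and
$0<\kappa\le1$ if $E=\R$, and there are functions $w_p\colon\Z^d\to E$ such
that
\[
|w_p(x)-p\cdot x|\le C,\qquad F_x(w_p+\zeta)\le C
\]
for all $x$ and all $\zeta\colon\Z^d\to I$. If $n\in\ell\N$ and $np\in E^d$,
then $w_p-w_p(0)\in\Omega_{n,p}$.
\end{lemma}

\begin{proof}
The compact set lies in the convex hull of finitely many points of $P$. Convex
combinations of the corresponding functions give admissible functions $w$ with
$w(x)-p\cdot x$ periodic and uniformly bounded.

If $E=\Z$, let $w_p:=\lfloor w\rfloor$. This is admissible, and modulo
constants only finitely many vectors $w_p[x+\Sigma]$ occur. If $E=\R$, let
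$w_p:=w$. The inequalities \eqref{constraints} hold with a uniform margin. For
small $\kappa$ the vectors $(w_p+\zeta)[x+\Sigma]$ therefore stay, modulo
constants, in a compact subset of $\{F_x<+\infty\}$.
\end{proof}

In particular $Z_{n,p}>0$. The measure
$\mu_{n,p}:=Z_{n,p}^{-1}e^{-J_n}\lambda$ belongs to $\cM$ and has slope $p$.

\begin{lemma}\label{estimates}
The measures $\mu_{n,p}$ have the following properties.
\begin{itemize}
\item[(i)] $|\sigma_n(p)|\le C$, and $\av{F_x}\le C$ for all $x$.
\item[(ii)] Let $D(u)=\min_{y\in Y}\,(c_y+u(y)-u(b))$, where $b\in\Z^d$, the
set $Y\subset\Z^d$ is finite and $c_y\in E\cup\{+\infty\}$. Then the sequence
$a_t:=\mu_{n,p}(D\ge t)$, $t\in\Z$, is log-concave.
\item[(iii)] $\av{|u(y)-u(y')|^{d+1}}\le C|y-y'|^{d+1}$, and the mean
oscillation of $u$ on a cube of side $r$ is at most $Cr$.
\item[(iv)] For each $m\in\ell\N$ and all large $n$, we have
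$\cH((\mu_{n,p})_{Q_m}|\nu_m)\le m^d\sigma_n(p)+C$, with $C$ independent of
$m$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Lemma \ref{reference} gives $Z_{n,p}\ge e^{-Cn^d}$, while (A) and
\eqref{forest} give $\int e^{-J_n/2}\,d\lambda\le e^{Cn^d}$. So
$|\sigma_n(p)|\le C$, and $\av{J_n}\le2\log\av{e^{J_n/2}}\le Cn^d$. The bound
on $\av{F_x}$ follows from translation invariance.

(ii) If $D(u)\ge t-1$ and $D(v)\ge t+1$, then $u\sqcup v$ and $u\sqcap v$
belong to $\Omega_{n,p}$ and satisfy $D\ge t$. Proposition \ref{midpoint} and
Theorem \ref{ineq}(ii) yield $a_{t-1}a_{t+1}\le a_t^2$.

(iii) Apply (ii) to $D=\pm(u(x+e_i)-u(x))$. By (i) and (A) there is a fixed
$k\in\N$ with $a_{-k}\ge3/4$ and $a_k\le1/4$. By log-concavity
$a_{(2j+1)k}\le3^{-j}$. This bounds all the moments of $D$, and the first
claim follows by the triangle inequality.

For the second, join each point of the cube to a corner through successive
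dyadic grids. At scale $2^j\le r$ there are at most $C(r/2^j)^d$ links. The
largest increment along these links has mean at most
$C(r/2^j)^{d/(d+1)}2^j$, and the sum of these bounds over $j$ is at most $Cr$.

(iv) Write $\mathrm{Ent}$ for the entropy with respect to $\lambda$, so that
$n^d\sigma_n(p)=\av{J_n}-\mathrm{Ent}(\mu_{n,p})$. Let $k=\lfloor n/m\rfloor$,
and place $k^d$ disjoint translates of $Q_m$ by vectors of $m\Z^d$ in $Q_n$.
Complete spanning trees of these cubes to a spanning tree of $Q_n$. This takes
at most $k^d+dmn^{d-1}$ further edges. The increment along each of them has
bounded first moment, hence entropy at most $C$. By subadditivity,
\[
\mathrm{Ent}(\mu_{n,p})\le k^d\,\mathrm{Ent}((\mu_{n,p})_{Q_m})
+C(k^d+mn^{d-1}).
\]
Also $\av{J_n}\ge k^d\av{H_m}$, because $0\le F^m_x\le F_x$. Subtracting and
dividing by $k^d$ gives (iv).
\end{proof}

The next Lemma shows that constraints rarely freeze the surface at an interior
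slope. We use the notation $z,\Gamma,B,\partial$ of Section \ref{subm}.

\begin{lemma}\label{unfrozen}
Given $z$ and $\theta>0$, there is $L$ such that, for all $n$ and $p$, the
restriction of $u$ to $\partial$ is flexible with $\mu_{n,p}$-probability at
least $1-\theta$.
\end{lemma}

\begin{proof}
By Lemma \ref{estimates}(i) we can choose $T\in\N$, independent of $L$, such
that $\max_{x\in\Gamma}F_x(u)<c_0T$ with probability at least $1-\theta/2$.

Let $c^*(y,b)$ be the infimum of $\sum_jc(y_j,y_{j+1})$ over all finite chains
from $y$ to $b$, with $c^*(b,b)=0$. Every admissible $u$ satisfies
$u(b)-u(y)\le c^*(y,b)$. For $Y\subset\partial$ set
\[
D_{b,Y}(u):=\min_{y\in Y}\,\big(c^*(y,b)+u(y)-u(b)\big),
\]
which is nonnegative almost surely.

Suppose that $u$ is admissible and that $D_{b,\partial}(u)\ge2T$ for all
$b\in\Gamma+\Sigma$. Define on $\bar B$
\[
v(y):=u(y)\vee\max_{b\in\Gamma+\Sigma}\big(u(b)+2T-c^*(y,b)\big).
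\]
By the triangle inequality for $c^*$, the function $v$ satisfies the
non-strict inequalities \eqref{constraints}. It equals $u$ on $\partial$ and
is at least $u+2T$ on $\Gamma+\Sigma$. Hence $u':=(u+T)\wedge(u\sqcup v)$ is
admissible on $\bar B$, is at least $u$, equals $u$ on $\partial$, and equals
$u+T$ on $\Gamma+\Sigma$. So it suffices to prove that, for each fixed $b$,
\begin{equation}\label{slack}
\mu_{n,p}(D_{b,\partial}<2T)\le CT/L\qquad\text{for large }L .
\end{equation}

Choose $\delta>0$ such that all the slopes $p\pm\delta e_j$ lie in a compact
subset of $U$. The functions $w_{p\pm\delta e_j}$ are admissible, so
\[
c^*(y,b)\ge p\cdot(b-y)+\delta|b-y|_\infty-C .
\]
Split $\partial$ into pieces $Y$ of diameter at most $\delta'L$, whose number
is bounded in terms of $\delta'$. The function $\av{u(y)}-p\cdot y$ is
periodic and uniformly bounded. Lemma \ref{estimates}(iii) therefore gives
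\[
\av{D_{b,Y}}\ge\delta(L-|b|_\infty)-C-C\delta'L\ge\delta L/2
\]
if $\delta'$ is fixed small enough and $L$ is large.

The sequence $a_t=\mu_{n,p}(D_{b,Y}\ge t)$ is log-concave and $a_0=1$. Thus
$a_{2Tj}\le a_{2T}^j$, and if $a_{2T}<1$ we get
\[
\av{D_{b,Y}}\le2T\sum_{j\ge0}a_{2Tj}\le\frac{2T}{1-a_{2T}} .
\]
Hence $1-a_{2T}\le4T/(\delta L)$. Summing over the pieces gives \eqref{slack}.
\end{proof}

\subsection{The periodic formula}\label{formula}

We prove Proposition \ref{periodic}. If $\cF(\mu)<+\infty$, then almost every
$u$ is admissible. So is $x\mapsto\av{u(x)}$, and therefore the slope of $\mu$
lies in $P$. Now let $p\in U$ and $p_n\to p$.

\smallskip\noindent
\emph{Step 1: from the torus to an invariant measure.}
Take a subsequence along which $\sigma_n(p_n)$ tends to its lower limit. By
Lemma \ref{estimates}(iii), a further subsequence of $\mu_{n,p_n}$ converges
weakly to some $\mu\in\cM$ with slope $p$. By Lemma \ref{estimates}(iv) and
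the lower semicontinuity of $\cH$,
\begin{equation}\label{first}
\sigma(p)\le\cF(\mu)\le\liminf_{n\to\infty}\sigma_n(p_n)<+\infty .
\end{equation}

\smallskip\noindent
\emph{Step 2: the function $s$.}
For $\cA\subset E^{Q_n}$ let $Z_n(\cA):=\int_{\cA}e^{-H_n}\,d\lambda$, where
$u(0)$ is now free. For $q\in\R^d$ and $\e>0$ set
\[
\cN_n(q,\e):=\Big\{u\in E^{Q_n}:\sum_{x\in Q_n}|u(x)-q\cdot x|<\e n^{d+1}\Big\},
\qquad s_n(q,\e):=-n^{-d}\log Z_n(\cN_n(q,\e)).
\]
Every sequence of values of $n$ has a subsequence along which $s_n(q,\e)$
converges, possibly to $+\infty$, for all rational $q$ and $\e$. We work along
such a subsequence. Since $\cN_n(q,\e)\subset\cN_n(q',\e+|q-q'|_1)$, the two
expressions in
\[
s(q):=\sup_{\e>0}\liminf_n s_n(q,\e)=\sup_{\e>0}\limsup_n s_n(q,\e)
\]
agree, and $s$ is lower semicontinuous. Also $s\ge-C_0$, because
$Z_n(\cN_n(q,\e))\le(2\e n+1)e^{C_0n^d}$.

If $u\in\cN_n(q,\e)$ and $v\in\cN_n(q',\e)$, then $u\sqcup v$ and $u\sqcap v$
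belong to $\cN_n(\frac{q+q'}2,\e+\frac1n)$. By Theorem \ref{ineq}(ii) the
function $s$ is midpoint convex, hence convex.

We claim that every $\mu\in\cM$ satisfies
\begin{equation}\label{second}
\cF(\mu)\ge\av{s(\xi)}\ge s(\av{\xi}).
\end{equation}
The second inequality is Jensen's. For the first, by monotone convergence it
suffices to show $\cF(\mu)\ge\av{\psi(\xi)}$ when $\psi\le s$ is continuous
and equals $-C_0$ outside a compact set.

Fix $\theta>0$. Cover that compact set by finitely many balls
$\{|q-q_j|_1<\e_j\}$, $j\ge1$, with $\e_j\le\theta$ and
$\liminf_ns_n(q_j,3\e_j)>\psi(q_j)-\theta$. Let $\cA_j$ be the set of $u$ with
$u(0)=0$ for which $j$ is the first index such that $u\in\cN_n(q_j,2\e_j)$.
Let $\cA_0$ be the remaining set. Adding to $u$ a constant in $E\cap[0,1)$, we
see that $\nu_n(\cA_j)\le Z_n(\cN_n(q_j,3\e_j))$ for $j\ge1$ and large $n$. By
\eqref{partition},
\[
n^{-d}\cH(\mu_{Q_n}|\nu_n)\ge\sum_{j\ge1}\mu(\cA_j)\psi(q_j)
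-C_0\,\mu(\cA_0)-\theta-o(1).
\]
By \eqref{ergodic}, $u\in\cN_n(\xi,\min_j\e_j)$ with probability tending to
one. On this event, $u\in\cA_0$ implies $\psi(\xi)=-C_0$, and $u\in\cA_j$ with
$j\ge1$ implies $|\xi-q_j|\le C\theta$. We let $n\to\infty$ and then
$\theta\to0$, and obtain \eqref{second} from the uniform continuity of $\psi$.

\smallskip\noindent
\emph{Step 3: back to the torus.} We show that along the same subsequence
\begin{equation}\label{third}
\limsup_n\sigma_n(p_n)\le s(p).
\end{equation}
Let $w:=w_{p_n}$ and $r(x):=\min_j(x_j\wedge(n-x_j))$. Fix a small $\delta>0$
and a large integer $C_1$, and define the pyramids
\begin{align*}
w^+&:=w\vee\Big(\min_j\big(w_{p_n+\delta e_j}\wedge
(w_{p_n-\delta e_j}+\lfloor\delta n\rfloor)\big)-C_1\Big),\\
w^-&:=w\wedge\Big(\max_j\big(w_{p_n-\delta e_j}\vee
(w_{p_n+\delta e_j}-\lfloor\delta n\rfloor)\big)+C_1\Big).
\end{align*}
Then $w^\pm=w$ where $r\le\rho$, and
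$\pm(w^\pm(x)-p_n\cdot x)\ge\delta r(x)-C$. By (S) and Lemma \ref{reference},
all the terms $F^n_x$ are bounded by $C$ on the sets $\cW^\pm:=w^\pm+I^{Q_n}$.

Let $\e$ be small and $\cN:=\cN_n(p,\e)$. For large $n$, every $u\in\cN$
satisfies $w^-+\kappa\le u\le w^+$ outside a set of at most $\e'n^d$ sites,
where $\e'=C\sqrt\e$. To see this, discard the sites with $r<\sqrt\e\,n$ and
apply Markov's inequality on the others.

Let $\cW_*^\pm$ be the set of $u$ such that $u-w^\pm\in I$ outside a set $D$
of at most $\e'n^d$ sites. Fix $D$ and the heights outside $D$, and consider
the terms of $H_n$ which involve a site of $D$. The integral of their
Boltzmann weight over $E^D$ is at most $C^{|D|}$, by \eqref{forest}. Over
$w^\pm+I^D$ it is at least $C^{-|D|}$. Summing over $D$, we obtain
\begin{equation}\label{star}
Z_n(\cW^\pm_*)\le e^{\omega(\e)n^d}Z_n(\cW^\pm),\qquad
\text{with }\omega(\e)\to0\text{ as }\e\to0 .
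\end{equation}

Let $\cN'$ be the set of $u\le w^++\kappa$ such that $u\ge w^-+\kappa$ outside
at most $\e'n^d$ sites. Let $\cD:=\{u:w^-\le u\le w^++\kappa\}$. If $u\in\cN$
and $v\in\cW^+$, then $u\vee v\in\cW_*^+$ and $u\wedge v\in\cN'$. If
$u\in\cN'$ and $v\in\cW^-$, then $u\vee v\in\cD$ and $u\wedge v\in\cW_*^-$. By
Theorem \ref{ineq}(i),
\[
Z_n(\cN)Z_n(\cW^+)\le Z_n(\cW_*^+)Z_n(\cN'),\qquad
Z_n(\cN')Z_n(\cW^-)\le Z_n(\cD)Z_n(\cW_*^-).
\]
With \eqref{star}, this gives $Z_n(\cN)\le e^{2\omega(\e)n^d}Z_n(\cD)$.

A function $u\in\cD$ satisfies $u-w\in I$ where $r\le\rho$. Its periodic
extension with slope $p_n$ therefore has $J_n(u)\le H_n(u)+Cn^{d-1}$. Since
$u(0)\in w(0)+I$ and $\lambda(I)\le1$, we get
$Z_n(\cD)\le e^{Cn^{d-1}}Z_{n,p_n}$. Letting $n\to\infty$ and then $\e\to0$
proves \eqref{third}.

\smallskip
By \eqref{second} we have $s\le\sigma$. Together with \eqref{first} and
\eqref{third}, this shows that $s=\sigma$ on $U$ and that
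$\sigma_n(p_n)\to\sigma(p)$ along the subsequence. The initial sequence was
arbitrary, so the whole sequence converges, and the measure of Step 1 is a
minimizer. This proves Proposition \ref{periodic}.

\subsection{The strict inequality}\label{strict}

We prove Theorem \ref{main}. Since $\sigma$ is convex on $U$, it suffices to
show that
\begin{equation}\label{goal}
2\sigma\Big(\frac{p+q}2\Big)<\sigma(p)+\sigma(q)
\qquad\text{for distinct }p,q\in U .
\end{equation}
Exchanging $p$ and $q$ if necessary, choose $i$ and $K\in\ell\N$ such that
$z=Ke_i$ satisfies $(p-q)\cdot z\ge6$. Take $p_n\to p$ and $q_n\to q$ with
$np_n,nq_n\in(2E)^d$. Then $r_n:=(p_n+q_n)/2$ satisfies $nr_n\in E^d$.

\smallskip\noindent
\emph{Step 1: the gain in one box.}
By Lemma \ref{estimates}(iii) there is $R\ge1$ such that
$\av{|u(z)-u(0)|^2}\le R/2$ under both $\mu_{n,p_n}$ and $\mu_{n,q_n}$. Choose
$L$ by Lemma \ref{unfrozen} with $\theta=1/(8R)$, and let $\eta$ denote the
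restriction of $u$ to $\partial$.

For large $n$, $g(\eta)$ is a conditional expectation of $u(z)-u(0)$. Its mean
is therefore $p_n\cdot z$ under the first measure and $q_n\cdot z$ under the
second. Under either measure, its truncation $g_R:=(-R)\vee(g\wedge R)$
satisfies
\[
\av{|g-g_R|}\le\av{g^2}/R\le1/2 .
\]

Apply Lemma \ref{estimates}(iv) to a translate of a cube $Q_m$ which contains
$\bar B$. It shows that the laws of $\eta$ modulo constants are uniformly
absolutely continuous with respect to one finite measure. By inner regularity
there are sets
\[
\cK_1\subset\{\eta\text{ flexible}\},\qquad\cK_2\subset\{W<+\infty\},
\]
invariant under the addition of constants and compact modulo constants, such
that for large $n$
\[
\mu_{n,p_n}(\eta\notin\cK_1)\le\frac1{4R},\qquad
\mu_{n,q_n}(\eta\notin\cK_2)\le\frac1{4R}.
\]
Define
\[
h_1:=\begin{cases}g_R&\text{on }\cK_1,\\-R&\text{elsewhere,}\end{cases}
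\qquad
h_2:=\begin{cases}g_R+2&\text{on }\cK_2,\\R&\text{elsewhere.}\end{cases}
\]
Then, for large $n$,
\begin{equation}\label{means}
\av{h_1}_{n,p_n}-\av{h_2}_{n,q_n}\ge(p_n\cdot z-1)-(q_n\cdot z+3)\ge1 .
\end{equation}

If $h_1(\eta)>h_2(\eta')$, then $\eta\in\cK_1$, $\eta'\in\cK_2$ and
$g(\eta)-g(\eta')\ge2$. These three conditions define a compact set of pairs
modulo constants. On this set $\Delta$ is continuous, and it is positive by
Proposition \ref{key}. Since $h_1-h_2\le2R$ and $\Delta\ge0$, there is
$\delta>0$, independent of $n$, such that
\begin{equation}\label{gain}
\Delta(\eta,\eta')\ge\delta\,\big(h_1(\eta)-h_2(\eta')\big)
\qquad\text{whenever }W(\eta),W(\eta')<+\infty .
\end{equation}

\smallskip\noindent
\emph{Step 2: adding up the boxes.}
Choose $x_1,\dots,x_M\in\ell\Z^d$ such that the sets $x_j+\bar B$ are disjoint
and lie in $Q_n\setminus\{0\}$. We can take $M\ge cn^d$, with $c>0$
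independent of $n$. Let $\eta_j(u)$ be the restriction of $u(x_j+\cdot)$ to
$\partial$.

No term of $J_n$ involves two of the boxes $x_j+B$. Integrating $e^{-J_n}$
over the heights in these boxes therefore gives $e^{-J^*_n}$, where
\[
J_n^*(u):=\sum_{j=1}^MW(\eta_j(u))+\sum\nolimits^{\prime}F_x(u)
\]
and the last sum is over the terms of $J_n$ which involve no box.

If $u\in\Omega_{n,p_n}$ and $v\in\Omega_{n,q_n}$, then $u\sqcup v$ and
$u\sqcap v$ belong to $\Omega_{n,r_n}$. By Proposition \ref{midpoint} and
\eqref{gain},
\[
J_n^*(u\sqcup v)+J_n^*(u\sqcap v)\le
\Big(J_n^*(u)-\delta\sum_jh_1(\eta_j(u))\Big)
+\Big(J_n^*(v)+\delta\sum_jh_2(\eta_j(v))\Big).
\]
We apply Theorem \ref{ineq}(ii) in the remaining variables, and then Jensen's
inequality, translation invariance and \eqref{means}. This gives
\[
\frac{Z_{n,r_n}^2}{Z_{n,p_n}Z_{n,q_n}}\ge
\Big\langle e^{\delta\sum_jh_1(\eta_j)}\Big\rangle_{n,p_n}
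\Big\langle e^{-\delta\sum_jh_2(\eta_j)}\Big\rangle_{n,q_n}
\ge e^{\delta M}.
\]
Thus $2\sigma_n(r_n)\le\sigma_n(p_n)+\sigma_n(q_n)-c\,\delta$ for all large
$n$. By Proposition \ref{periodic} we can pass to the limit, which proves
\eqref{goal} and the Theorem.

\section{Examples}\label{examples}

The discrete total variations of \cite{CGL} give a first family. Let
$F\colon\{0,1\}^\Sigma\to[0,+\infty)$ be submodular and vanish on the two
constant vectors. Extend it by
\[
F(u):=\int_{-\infty}^{+\infty}F(\chi_{\{u>t\}})\,dt ,
\]
and assume (A). For every $\beta>0$ the function $\beta F$ is a finite
submodular potential. It defines a solid-on-solid model with many-body
interactions. The limit density found in \cite{CGL}, which corresponds to zero
temperature, is the piecewise linear function $p\mapsto F(p\cdot\Sigma)$. By
Theorem \ref{main}, at every positive temperature the surface tension is
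instead strictly convex on all of $\R^d$.

For an example with arbitrary growth, let $\Sigma=\{0,1\}^d$ and
\begin{equation}\label{oscillation}
F(u)=V(\osc u),\qquad\osc u:=\max_\Sigma u-\min_\Sigma u ,
\end{equation}
where $V\colon[0,+\infty)\to[0,+\infty)$ is convex and strictly increasing.
Each of $\osc(u\vee v)$ and $\osc(u\wedge v)$ is at most the larger of
$\osc u$ and $\osc v$, and their sum is at most $\osc u+\osc v$. This gives
(S), and (A) holds after adding a constant to $V$. For $d\ge2$ the energy is
not a sum of pair interactions, since on binary configurations it contains the
monomial $\prod_{y\in\Sigma}u(y)$. There is no Lipschitz constraint either, so
the strict convexity theorems of \cite{S} and \cite{LT} do not apply.
Theorem \ref{main} gives strict convexity on $\R^d$ for every such $V$.

We may also set $F=+\infty$ in \eqref{oscillation} unless $u(e_i)\le u(0)$ for
all $i$. This is a model of monotone surfaces with unbounded steps, and its
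surface tension is strictly convex on $U=(-\infty,0)^d$.

Finally, let $E=\Z$, and let $(F_x)$ be a periodic family which is bounded
below and satisfies (S) and (G). Suppose that $F_x(u)<+\infty$ forces
$|u(e_i)-u(0)|\le C$ for all $i$. Then (A) holds after adding a constant.
These are Lipschitz models of the kind studied in \cite{LT}. There, the
additional condition on $\sigma$ at $\partial U$ is verified for submodular
potentials invariant under all of $\Z^d$. Theorem \ref{main} gives strict
convexity for every period, with no such condition.

\begin{thebibliography}{99}

\bibitem{AKM} S. Adams, R. Koteck\'y and S. M\"uller, \emph{Strict convexity
of the surface tension for non-convex potentials}, arXiv:1606.09541.

\bibitem{AD} R. Ahlswede and D. E. Daykin, \emph{An inequality for the weights
of two families of sets, their unions and intersections}, Z. Wahrsch. Verw.
Gebiete 43 (1978), 183--185.

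\bibitem{AK} R. Ahlswede and L. H. Khachatrian, \emph{Towards characterizing
equality in correlation inequalities}, European J. Combin. 16 (1995),
315--328.

\bibitem{BO} A. Bufetov and E. Obukhov, \emph{The limit shape of uniform
alternating sign matrices}, arXiv:2612.02173.

\bibitem{CGL} A. Chambolle, A. Giacomini and L. Lussardi, \emph{Continuous
limits of discrete perimeters}, M2AN Math. Model. Numer. Anal. 44 (2010),
207--230.

\bibitem{CKP} H. Cohn, R. Kenyon and J. Propp, \emph{A variational principle
for domino tilings}, J. Amer. Math. Soc. 14 (2001), 297--346.

\bibitem{CD} C. Cotar and J.-D. Deuschel, \emph{Decay of covariances,
uniqueness of ergodic component and scaling limit for a class of $\nabla\phi$
systems with non-convex potential}, Ann. Inst. Henri Poincar\'e Probab. Stat.
48 (2012), 819--853.

\bibitem{Dario} P. Dario, \emph{Hydrodynamic limit for a class of degenerate
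convex $\nabla\varphi$-interface models}, arXiv:2409.20405.

\bibitem{DGI} J.-D. Deuschel, G. Giacomin and D. Ioffe, \emph{Large deviations
and concentration properties for $\nabla\varphi$ interface models}, Probab.
Theory Related Fields 117 (2000), 49--111.

\bibitem{HKS} D. Halikias, B. Klartag and B. A. Slomka, \emph{Discrete
variants of Brunn--Minkowski type inequalities}, Ann. Fac. Sci. Toulouse Math.
(6) 30 (2021), 267--279.

\bibitem{KR} S. Karlin and Y. Rinott, \emph{Classes of orderings of measures
and related correlation inequalities. I}, J. Multivariate Anal. 10 (1980),
467--498.

\bibitem{KL} B. Klartag and J. Lehec, \emph{Poisson processes and a
log-concave Bernstein theorem}, Studia Math. 247 (2019), 85--107.

\bibitem{LT} P. Lammers and M. Tassy, \emph{Macroscopic behavior of Lipschitz
random surfaces}, arXiv:2004.15025.

\bibitem{Lo} L. Lov\'asz, \emph{Submodular functions and convexity}, in
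Mathematical Programming: The State of the Art, Springer, 1983, 235--257.

\bibitem{Mu} K. Murota, \emph{Discrete Convex Analysis}, SIAM, 2003.

\bibitem{Pr} A. Pr\'ekopa, \emph{On logarithmic concave measures and
functions}, Acta Sci. Math. (Szeged) 34 (1973), 335--343.

\bibitem{S} S. Sheffield, \emph{Random surfaces}, Ast\'erisque 304 (2005).

\end{thebibliography}

\end{document}
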